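\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,epigraph}
\usepackage[margin=28mm]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{question}{Question}

\newcommand\Z{{\mathbb Z}}
\newcommand\one{{\mathbf 1}}
\newcommand\PP{{\mathcal P}}
\newcommand\CC{{\mathcal C}}
\newcommand\eps{\varepsilon}
\DeclareMathOperator\cl{cl}

\begin{document}
\title{Engel groups generated by finite automata}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
  We show that a finite automaton can generate an Engel group that is
  not nilpotent. For every prime $p$ we construct an invertible Mealy
  automaton on $p+1$ letters whose group is an infinite $p$-group in
  which every sequence $[x,y],[[x,y],y],\dots$ reaches the identity.

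  For $x,y$ of length at most $L$, both the number of commutators
  needed and the order of $x$ are at most exponential in the iterated
  logarithm of $L$. The group also satisfies every other two-variable
  iterated identity of the finite $p$-groups.

  The automaton simulates a larger one, which simulates a still larger
  one, and so on. Each simulation uses up a bounded number of terms of
  the Frattini series, and eliminates the words that are too short.
\end{abstract}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}
\epigraph{Great fleas have little fleas upon their backs to bite 'em,
  and little fleas have lesser fleas, and so ad infinitum.}{Augustus
  De Morgan, \emph{A Budget of Paradoxes}}

In a finite $p$-group, the sequences $x,x^p,x^{p^2},\dots$ and
$x,[x,y],[[x,y],y],\dots$ both reach the identity. The first property
defines the $p$-groups in general, and the second the \emph{Engel
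  groups}. Golod~\cite{golod} showed that a finitely generated group
may have both properties and still be infinite, hence not
nilpotent. His groups are obtained by imposing infinitely many
relations, one after the other.

For the first property, automata soon supplied examples that are
described by a finite amount of
data~\cite{aleshin,grigorchuk,gupta-sidki}. Bartholdi~\cite{bartholdi}
stressed the interest of finding explicit examples for the second
property too, and looked for them among automaton groups. He gave a
partial algorithm that tests the Engel property, and found that the
two most natural candidates, the Grigorchuk and Gupta--Sidki groups,
do not have it.

In this text we prove that non-nilpotent Engel automaton groups exist
(Theorem~\ref{thm:engel}). The difficulty is that an automaton behaves
in the same way at all depths of the tree on which it acts, while the
known mechanisms behind the Engel property need a parameter that tends
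to infinity. We let the automaton compute that parameter. Moreover,
every state of the automaton is a generator, and the group acts on
every input. The computation must therefore be organized so that no
product of states, and no malformed input, can do any harm.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Automaton groups}\label{ss:automata}
An \emph{invertible Mealy automaton} $\Phi$ consists of a finite
stateset $Q$, a finite alphabet $X$, and for each $q\in Q$ a
permutation $x\mapsto x^q$ of $X$ and a map $x\mapsto q@x$ from $X$ to
$Q$. The states act on the right on $X^*$ by
$(x\xi)^q=x^q\,\xi^{q@x}$, and generate the \emph{automaton group}
$G(\Phi)$.

We shall mostly work in the free group $F=F(Q)$, with word length
$|\cdot|$. It acts on $X^*$, and every $w\in F$ has \emph{sections}
$w@\xi\in F$, determined by
\[(ww')@\xi=(w@\xi)(w'@\xi^w),\qquad w@(\xi\xi')=(w@\xi)@\xi'.\]
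They satisfy $(\xi\xi')^w=\xi^w(\xi')^{w@\xi}$ and $|w@\xi|\le|w|$.

Fix from now on a prime $p$, and write $K=\Z/p\Z$. Its elements are
called \emph{digits}. The \emph{Frattini series} of a group $H$ is
given by
\[H^{[0]}=H,\qquad H^{[d+1]}=(H^{[d]})^p\,[H^{[d]},H^{[d]}].\]
We have $(H^{[d]})^{[e]}=H^{[d+e]}$, and every homomorphism $H\to H'$
maps $H^{[d]}$ into $(H')^{[d]}$. A word lies in $F^{[1]}$ if and only
if all its exponent sums are divisible by $p$.

Two remarks will be used constantly. First, if $H$ acts on some $K^m$
by translations, then $H^{[1]}$ acts trivially. Second, if a subgroup
$U\le F$ fixes $\xi$, then $w\mapsto w@\xi$ is a homomorphism
$U\to F$. In particular,
\begin{equation}\label{eq:add}
  \text{if $F^{[d]}$ fixes $\xi$ and $F^{[e]}$ fixes $\xi'$, then
    $F^{[d+e]}$ fixes $\xi\xi'$.}
\end{equation}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
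\section{Engel identities}
Write $x^y=y^{-1}xy$ and $[x,y]=x^{-1}x^y$, and set $E_0(x,y)=x$ and
$E_{c+1}(x,y)=[E_c(x,y),y]$. A group is \emph{Engel} if for all its
elements $g,h$ there is $c$ with $E_c(g,h)=\one$. Define
$\tau_0=2$ and $\tau_{k+1}=2^{\tau_k}$, and let $\log^*L$ be the least
$k$ with $\tau_k\ge L$.

\begin{theorem}\label{thm:engel}
  For every prime $p$ there is an invertible Mealy automaton, over an
  alphabet of $p+1$ letters, that generates an infinite Engel
  $p$-group $G$. In particular, $G$ is not nilpotent.

  Furthermore, there is a constant $A$ such that, if $g,h\in G$ have
  length at most $L$, then the order of $g$ is at most $A^{1+\log^*L}$,
  and $E_c(g,h)=\one$ for all $c\ge A^{1+\log^*L}$.
\end{theorem}

The bound on $c$ cannot be replaced by a constant: automaton groups are
residually finite, and by a theorem of Wilson~\cite{wilson} a finitely
generated residually finite group satisfying a law $E_c$ is nilpotent.
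Other iterated identities are treated in~\S\ref{ss:other}. All these
results follow from one property of the automaton: short words that lie
deep in the Frattini series generate a small group.

\begin{theorem}\label{thm:frattini}
  For every prime $p$ there are an invertible Mealy automaton $\Phi$
  over $p+1$ letters, with stateset $Q$, and an integer $C$, with the
  following properties. The group $G(\Phi)$ is infinite. For every
  $k\ge1$, the words of length less than $\tau_k$ in $F(Q)^{[Ck]}$
  generate in $G(\Phi)$ a subgroup $H_k$ with $H_k^{[Ck]}=\{\one\}$.
\end{theorem}

The earlier results on the Engel property in automaton groups are
mostly negative. Bartholdi~\cite{bartholdi} showed that the Engel
elements of Grigorchuk's group have order at most $2$, and that the
Gupta--Sidki group has no non-trivial one. Further groups without
non-trivial Engel elements were found by Fern\'andez-Alcober, Garreta
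and Noce~\cite{fgn}, and restrictions for weakly branch groups by
Fern\'andez-Alcober, Noce and Tracey~\cite{fnt}.
Gillibert~\cite{gillibert} constructed an automaton group with
undecidable Engel problem. He, and Bartholdi and
Mitrofanov~\cite{bm}, encoded computations in automata so as to
control the behaviour of prescribed elements. Here we need to control
all elements at once.

The closest positive result is due to
Petschick~\cite{petschick:engel}, who constructed finitely generated
Engel branch groups. They act on trees of unbounded valency, and their
generators are not given by finite automata. On such trees he had also
obtained a $2$-group whose element orders are at most exponential in
$\log^*L$, while on regular trees he obtained the bounds
$L^\epsilon$~\cite{petschick:period}. Theorem~\ref{thm:engel} achieves
the former type of bound on a regular tree, with a finite automaton.

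We borrow three ideas. From Petschick we take the use of elementary
abelian groups of growing rank, in which a short word cannot travel
between two distant points. From Bartholdi we take the reduction of the
Engel sequence to a difference operator on cyclic tuples. The idea of a
finite device that simulates ever larger versions of itself comes from
the cellular automata of G\'acs~\cite{gacs} and the tile sets of Durand,
Romashchenko and Shen~\cite{drs}. No result of these papers is needed
in the proofs.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Programs}\label{ss:programs}
We first describe automata of a special shape, depending on an integer
$r$ called the \emph{level}. Put
\[r^+=2^{\lfloor\sqrt r\rfloor},\qquad n=n(r)=p^r-2-r^+.\]
We only consider levels so large that $r<r^+\le n(r)$.

Let $\CC$ be the set of subsets of $\{1,2,3\}$, and let
\[B=\{1,2\}\times\{0,1\}\times\CC\times K.\]
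The elements of $B$ are called \emph{buffers}. The four coordinates of a
buffer are its \emph{side}, its \emph{alarm}, its \emph{match set} and
its \emph{register}. The \emph{clean} buffer of side $j$ is
$b_j=(j,0,\{1,2,3\},0)$. We identify $K$ with an arbitrary subset of
$B$ of size $p$. The set $B$ does not depend on $r$.

The \emph{addresses} of level $r$ are the elements of $K^r$. In
lexicographic order, the first two are written $\ell_1,\ell_2$. The
others are called \emph{cells}, and are numbered $1,\dots,n+r^+$. The
cells $1,\dots,n$ are the \emph{tape cells}. An \emph{agent} is a pair
$(v,\omega)$ formed by an address $v$ and a \emph{memory}
$\omega\in B$. An agent with address $\ell_j$ is a
\emph{$j$-leaf}. We set
\[Q_r=B\sqcup(K^r\times B),\qquad F_r=F(Q_r).\]

\begin{definition}
  A \emph{rule} is a tuple $\rho=(\beta,\gamma,E,\psi,\delta)$, where
  $E\subseteq\CC\times K$ and
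  \[\beta,\psi\colon B\to K,\qquad\gamma\colon B\times K\to B,\qquad
    \delta\colon\CC\times K\times B\to B\sqcup\{\dagger\}.\]
  An \emph{instruction} of level $r$ is a pair $(\rho,i)$ formed by a
  rule and a cell $i$, called its \emph{pointer}.
\end{definition}

There are finitely many rules, and they do not depend on $r$. Given the
pointer $i$, the \emph{class} $\cl(v)\in\CC$ of an address $v$ is
$\{1\}$, $\{2\}$, $\{3\}$ if $v=\ell_1$, $\ell_2$, $i$ respectively,
and is empty otherwise. An instruction makes each letter of $Q_r$ act
on pairs of digits $(t,x)$, and assigns it a section. For a buffer $b$
and an agent $q=(v,\omega)$, we put
\begin{align*}
  (t,x)^b&=(t+\beta(b),\,x), & b@(t,x)&=\gamma(b,x),\\
  (t,x)^q&=\big(t,\,x+\psi(\omega)\chi_E(\cl(v),t)\big), &
  q@(t,x)&=\big(v,\,\delta(\cl(v),t,\omega)\big).
\end{align*}
Here $\chi_E$ is the indicator function of $E$. If $\delta$ takes the
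value $\dagger$, then the section is $\one$ instead, and we say that $q$
\emph{dies}. Thus buffers read $x$ and translate $t$, while agents read
$t$ and translate $x$.

\begin{definition}
  A \emph{program} of level $r$ is a finite directed graph whose edges
  are labeled by instructions of level $r$. A \emph{history} is a finite
  path in that graph, together with a pair of digits for each of its
  edges. We write it $(e_1;t_1,x_1)\cdots(e_m;t_m,x_m)$.
\end{definition}

The group $F_r$ acts on histories, with sections in $F_r$, by the
formulas of~\S\ref{ss:automata}. It changes the digits and never the
path. The remarks of~\S\ref{ss:automata} remain valid. For a vertex
$c$, let $N(c)$ be the normal subgroup of $F_r$ consisting of the words
that fix all histories starting at $c$.

Let $R_r$ be the normal closure in $F_r$ of the words $q^p$ and
$[q,q']$, where $q,q'$ are both buffers or both agents.

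\begin{lemma}\label{lem:relations}
  The group $R_r$ fixes every history, and contains the sections of its
  elements.
\end{lemma}
\begin{proof}
  Agents do not change $t$. They translate $x$ by amounts that depend
  only on $t$, and their sections depend only on $t$. Hence a defining
  word made of agents fixes $(t,x)$, and its section is trivial or a
  word of the same form. The same holds for buffers, with $t$ and $x$
  exchanged. The lemma follows by induction on the length of the
  history.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{A program that simulates its successor}\label{ss:simulation}
A letter of level $r^+$ will be represented at level $r$ by a leaf,
conjugated by a buffer and by some cells. The cells spell an address,
the buffer does the bookkeeping, and the leaf holds the memory. Buffers
of level $r^+$ will be represented on side $1$, and agents on side
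$2$. Nothing forces the digits of a history to take the values that we
intend. We shall arrange that every deviation kills one whole side, and
that a single side generates an abelian group.

\subsection{The program}
Let $P$ be the table of a nondeterministic Turing machine, with a
read-only input tape and a one-sided work tape over $K$. We define a
program $\PP(P,r)$ of level $r$. It has a base vertex $o$. On leaving
$o$ it chooses an arbitrary rule $\rho'=(\beta',\gamma',E',\psi',\delta')$,
which it remembers until it returns to $o$. It then goes through the
five phases below.

Whatever is not mentioned is left unchanged, and the pointer is the cell
$1$ unless it is specified. The letters $t,x$ stand for the digits as
they are seen by the buffer or agent in question. We write $\omega$ for
the memory of an agent, and $S,y$ for the match set and register of a
buffer.

\begin{description}
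\item[(1) Sorting.] One instruction for each of $j=1,2$. Buffers of side
  $j$ add $1$ to $t$. The $j$-leaves die unless $t=1$, and all other
  agents die unless $t=0$.

\item[(2) Computing.] For a tape cell $i$ and $\sigma,\sigma'\in K$, the
  \emph{test} $T(i,\sigma,\sigma')$ is the following instruction, with
  pointer $i$. Agents with address $i$ add $1$ to $x$ if
  $\omega=\sigma$, and in all cases replace $\omega$ by
  $\sigma'$. Buffers of side $1$ raise their alarm if $x\ne0$. Buffers
  of side $2$ raise it if $x\ne1$.

  The program runs $P$ on the input $(P,r^+,\rho')$, with $r^+$ written
  in unary. Its vertices record the state of $P$ and the positions of
  the two heads, but not the contents of the work tape. For every
  $\sigma$, each transition of $P$ that reads $\sigma$ and writes
  $\sigma'$ at position $i$ gives an edge labeled
  $T(i,\sigma,\sigma')$. Transitions that leave the positions
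  $1,\dots,n$ are omitted. The phase ends if and when $P$ accepts.

\item[(3) Sweeping.] For $i=1,\dots,n$ in turn, the program chooses
  $\sigma\in K$ and performs $T(i,\sigma,\sigma)$. If $i\le r^+$, this
  test is followed by a \emph{comparison}, with pointer $n+i$. In it,
  agents with address $n+i$ add $1$ to $x$ and replace $\omega$ by
  $0$. Buffers of side $1$ raise their alarm if $x\ne0$. Buffers of side
  $2$ remove $3$ from $S$ if $x\ne\sigma$, and for $j=1,2$ they remove
  $j$ from $S$ if $x$ is not the $i$th digit of the address $\ell_j$ of
  level $r^+$.

\item[(4) Alarms.] One instruction for each of $j=1,2$. Buffers of side
  $j$ whose alarm is raised add $1$ to $t$. All leaves die unless $t=0$.

\item[(5) Executing.] This phase has four parts.
  \begin{description}
  \item[(5a)] The $1$-leaves add $\beta'(\omega)$ to $x$. Buffers of side
    $2$ copy $x$ to their register.
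  \item[(5b)] Buffers of side $2$ add $\chi_{E'}(S,y)$ to $t$. The
    $1$-leaves die unless $t=0$. The $2$-leaves add $\psi'(\omega)$ to
    $x$ if $t=1$. Buffers of side $1$ copy $x$ to their register.
  \item[(5c)] One instruction for each $(S_0,y_0)\in\CC\times
    K$. Buffers of side $2$ add $1$ to $t$ if $(S,y)=(S_0,y_0)$. The
    $1$-leaves die unless $t=0$. If $t=1$, the $2$-leaves replace
    $\omega$ by $\delta'(S_0,y_0,\omega)$, and die if this is $\dagger$.
  \item[(5d)] Buffers of side $1$ add $y$ to $t$. The $2$-leaves die
    unless $t=0$. The $1$-leaves replace $\omega$ by
    $\gamma'(\omega,t)$. Every buffer of side $j$ becomes $b_j$. This
    edge returns to $o$.
  \end{description}
\end{description}

Each of these steps is an instruction in the sense
of~\S\ref{ss:programs}. The visits to $o$ cut every path into
\emph{fragments}, and a fragment from $o$ to $o$ is called a
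\emph{round}. We use the same words for histories. A fragment may be
very long, but it uses up little of the Frattini series:

\begin{lemma}\label{lem:cost}
  Put $\kappa=16p+15$. Then $F_r^{[\kappa]}$ fixes every fragment.
\end{lemma}
\begin{proof}
  For a single instruction, $F_r$ acts on $t$ by translations, and
  $F_r^{[1]}$ fixes $t$ and acts on $x$ by translations. So $F_r^{[2]}$
  fixes $(t,x)$. A fragment has at most $8p+7$ instructions outside
  phases (2) and (3). During these two phases, buffers change no digit,
  and the behaviour of agents does not depend on the digits. Hence $F_r$
  acts by translations on all the digits of these phases together, and
  $F_r^{[1]}$ fixes them. Now apply~\eqref{eq:add}.
\end{proof}

\subsection{Choice of the Turing machine}
A vertex of $\PP(P,r)$ records a place in the list above, a rule, and
at most a state of $P$, two head positions, an index $i\le n$ and a
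digit. We encode vertices by self-delimiting strings over $K$, of length
$O(|P|+r)$. By the description above, one can decide in time polynomial
in $|P|+r$ whether two given vertices are joined by an edge with a given
label.

A \emph{tape} is an element $z\in K^n$. It \emph{holds} a vertex of
$\PP(P,r^+)$ if the code of that vertex appears in $z$ starting at
position $r^++1$. A tape holds at most one vertex.

\begin{lemma}\label{lem:turing}
  There are a table $P$ and an integer $r_0$ such that the following
  holds for all $r\ge r_0$. Every vertex of $\PP(P,r^+)$ is held by some
  tape. Moreover, consider the accepting runs of $P$ on input
  $(P,r^+,\rho')$ that stay within the first $n$ positions of the work
  tape.
  \begin{enumerate}
  \item If such a run transforms $z$ into $z'$, then $z$ and $z'$ hold
    vertices $c$ and $c'$, and $\PP(P,r^+)$ has an edge from $c$ to $c'$
    with rule $\rho'$ and pointer $z'_1\cdots z'_{r^+}$.
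  \item If $z$ holds $c$, then every edge leaving $c$ with rule $\rho'$
    arises in this way from a run starting with $z$.
  \end{enumerate}
\end{lemma}
\begin{proof}
  Consider the following machine. Its input is a triple
  $(P',s,\rho')$, in which $P'$ is an arbitrary table. It reads the code
  of a vertex $c$ of $\PP(P',s)$ from position $s+1$ of its work tape,
  and treats what lies beyond that code as uninitialized memory. It
  guesses an edge of $\PP(P',s)$ leaving $c$ with rule $\rho'$, and
  checks its guess. It then writes the $s$ digits of the pointer of that
  edge, followed by the code of its endpoint, and accepts. It does not
  accept if it finds no code or if the check fails. When the code is
  present, all this can be done in space polynomial in $|P'|+s$.

  This description does not refer to the machine's own table. Let $P$ be
  that table. For $P'=P$ and $s=r^+$ the space required is
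  $2^{O(\sqrt r)}$, which is less than $n(r)$ when $r$ is large.
\end{proof}

We fix this $P$, and assume $r_0\ge64$. For $r\ge r_0$ we write
$\PP_r=\PP(P,r)$, and we let $N_r$ be the intersection of the groups
$N(c)$ over all vertices $c$ of $\PP_r$.

\subsection{Dressed leaves}
Fix $r\ge r_0$, and put $m=n+r^+$. Given a tape $z$, define agents
$a_i=(i,z_i)$ for $i\le n$ and $a_i=(i,0)$ for $n<i\le m$. For
$u\in K^m$ write $a^u=a_1^{u_1}\cdots a_m^{u_m}$, with exponents taken in
$\{0,\dots,p-1\}$, and $a^{-u}=(a^u)^{-1}$.

\begin{definition}
  A \emph{dressed leaf} is a triple $(u,b,\omega)\in K^m\times B\times
  B$. Its side is the side $j$ of $b$. We write $Y=Y_1\sqcup Y_2$ for the
  set of dressed leaves, divided according to side. For each tape $z$ we
  define a homomorphism $\lambda_z\colon F(Y)\to F_r$ by
  \[\lambda_z(u,b,\omega)=a^u\;b\;(\ell_j,\omega)\;b^{-1}\;a^{-u}.\]
\end{definition}

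We let the tape evolve along paths: the test $T(i,\sigma,\sigma')$
replaces $z_i$ by $\sigma'$, and other instructions leave $z$
unchanged. The test is \emph{truthful} if $z_i=\sigma$ just before it.

\begin{lemma}\label{lem:dressed}
  Let $e$ be an edge of $\PP_r$ that changes the tape $z$ into $z'$, and
  let $(u,b,\omega)\in Y_j$. Consider the action of
  $\lambda_z(u,b,\omega)$ on $(e;t,x)$.
  \begin{enumerate}
  \item Its leaf sees the digit $t+\beta(b)$. Its buffer sees the digit
    $x+u_i$ if $e$ is a truthful test or a comparison with pointer $i$,
    and sees $x$ otherwise.
  \item Its section is trivial if the leaf dies. Otherwise it is
    $\lambda_{z'}(u,b',\omega')$, where $b'$ and $\omega'$ are the new
    values of the buffer and of the leaf's memory.
  \item It fixes $t$. It also fixes $x$, unless $j=1$ and $e$ is
    in~\emph{(5a)}, or $j=2$ and $e$ is in~\emph{(5b)}. In these two
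    cases it translates $x$, and neither the translation nor the section
    depends on $x$.
  \end{enumerate}
\end{lemma}
\begin{proof}
  Follow the five factors. The word $a^u$ moves $(t,x)$ to $(t,x+s)$,
  where $s=u_i$ or $s=0$ as in the statement. The buffer moves this to
  $(t+\beta(b),x+s)$, and the leaf adds some $\varphi$ to the second
  coordinate. The last two factors bring the pair to $(t,x+\varphi)$.

  The sections of $a^u$ and $a^{-u}$ are inverse to each other, because
  they are taken at the same $t$. The sections of $b$ and $b^{-1}$ are
  $\gamma(b,x+s)$ and $\gamma(b,x+s+\varphi)^{-1}$. Now $\varphi=0$
  outside the two cases named in the statement, and in those two cases
  buffers of side $j$ do not read $x$. So these sections are also inverse
  to each other.

  Finally, the sections of the $a_i$ are the agents $a_i$ associated
  with $z'$, except in phase (1) when $t\ne0$. In that case the leaf
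  dies too, and the whole section is trivial.
\end{proof}

Once an initial tape is chosen, $F(Y)$ therefore acts on histories, with
sections in $F(Y)$, and $\lambda_z(w)@h=\lambda_{z'}(w@h)$ where $z'$ is
the final tape. This action changes only the $x$-digits of (5a) and
(5b), which we call the \emph{active} digits.

\begin{corollary}\label{cor:dressed}
  For every initial tape, $F(Y)^{[2]}$ fixes every fragment, and
  $F(Y_1)^{[1]}$ and $F(Y_2)^{[1]}$ fix every history.
\end{corollary}
\begin{proof}
  A fragment has at most two active digits, and each is acted upon by
  translations. A dressed leaf of side $j$ translates the active digits
  of one kind, by amounts that depend only on the remaining digits, and
  $F(Y_j)$ fixes those. So $F(Y_j)$ acts by translations on each of its
  orbits.
\end{proof}

\subsection{One round}
We now represent the letters of level $r^+$ by dressed leaves. For a
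buffer $b$ and an agent $(v,\omega)$ of level $r^+$, put
\[\eps(b)=(0,\,b_1,\,b),\qquad
  \eps(v,\omega)=\big((\underbrace{1,\dots,1}_n,v),\,b_2,\,\omega\big).\]
This is an injection $Q_{r^+}\to Y$, and it extends to a homomorphism
$\eps\colon F_{r^+}\to F(Y)$. For $u\in K^m$, we write
$u+\eps(Q_{r^+})$ for the set obtained from $\eps(Q_{r^+})$ by adding $u$
to all first coordinates. A subset of $Y$ is \emph{admissible} if it is
$Y_1$, or $Y_2$, or of the form $u+\eps(Q_{r^+})$.

Call the $t$-digits of (1), (4), (5b), (5c) and (5d) \emph{guarded}. A
round, with a given initial tape, is \emph{honest} if its guarded digits
vanish, its tests are truthful, and its $x$-digits in phases (2) and (3)
vanish.

\begin{lemma}\label{lem:round}
  Let $h$ be a round, with initial tape $z$ and final tape $z'$.
  \begin{enumerate}
  \item There is an admissible set $\Sigma$ such that
    $w@h\in F(\Sigma)$ for all $w\in F(Y)$.
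  \item If $h$ is not honest, then there is $j$ such that
    $\eps(w)@h\in F(Y_j)$ for all $w\in F_{r^+}$.
  \item If $h$ is honest, then it determines an edge $e'$ of
    $\PP_{r^+}$, from the vertex held by $z$ to the vertex held by
    $z'$. Let $t',x'$ be the active digits of $h$. For $w\in F_{r^+}$, the
    word $\eps(w)$ acts on them as $w$ acts on $(e';t',x')$, and
    \[\eps(w)@h=\eps\big(w@(e';t',x')\big).\]
  \end{enumerate}
\end{lemma}
\begin{proof}
  The successive letters of a word of $F(Y)$ act on rounds that differ
  from $h$ only in their active digits. The case distinctions below, and
  the set $\Sigma$, do not involve these digits. It therefore suffices to
  follow individual dressed leaves.

  Suppose that a guarded digit is non-zero. If it is in phase (1), all
  dressed leaves die. Otherwise, at that edge there is a side whose
  buffers add nothing to $t$ and whose leaves die unless they see
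  $0$. That whole side dies, so the first two claims hold.

  Suppose from now on that the guarded digits vanish. Then a dressed leaf
  whose alarm is raised in phase (2) or (3) dies in phase (4). At an
  untruthful test all buffers see the same digit, which cannot be both
  $0$ and $1$. So again one whole side dies.

  Suppose next that all tests are truthful. Each cell $i$ is the pointer
  of exactly one edge in phase (3); let $-u_i$ be the $x$-digit at that
  edge. By Lemma~\ref{lem:dressed}, a dressed leaf $(u',b,\omega)$ of side
  $1$ can survive only if $u'=u$. One of side $2$ can survive only if
  $u'_i=u_i+1$ for all tape cells $i$. All buffers are clean at the end of
  the round. This proves the first claim, with
  $\Sigma=u+\eps(Q_{r^+})$. If some $x$-digit in phase (2) or (3) is
  non-zero, then all the $\eps(b)$ with $b\in B$ raise their alarm and
  die. This proves the second claim.

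  Finally let $h$ be honest. Then phase (2) is a genuine accepting run of
  $P$ on the tape $z$, and phase (3) does not alter the tape. By
  Lemma~\ref{lem:turing} we obtain an edge $e'$ with rule $\rho'$ and
  pointer $z'_1\cdots z'_{r^+}$. No element of $\eps(Q_{r^+})$ raises its
  alarm, or dies before phase (5). In the comparisons, the buffer of
  $\eps(v,\omega)$ sees the digits of $v$. After phase (3), its match set
  is therefore the class $\cl(v)$ with respect to the pointer of $e'$.

  The dressed leaf $\eps(b)$ adds $\beta'(b)$ to $t'$ in (5a), records
  $x'$ in (5b), and becomes $\eps(\gamma'(b,x'))$ in (5d). The dressed leaf
  $\eps(v,\omega)$ records $t'$ in (5a), and adds
  $\psi'(\omega)\chi_{E'}(\cl(v),t')$ to $x'$ in (5b). Its leaf sees the
  digit $1$ at exactly one instruction of (5c), where it replaces $\omega$
  by $\delta'(\cl(v),t',\omega)$ or dies. These are the formulas that
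  define the action and the sections of $b$ and $(v,\omega)$ at
  $(e';t',x')$.
\end{proof}

\begin{corollary}\label{cor:lift}
  For every tape $z$ we have
  $\lambda_z\eps\big(N_{r^+}^{[3]}\big)\le N(o)$.
\end{corollary}
\begin{proof}
  Let $h$ be a history starting at $o$, and let $h_0$ be its longest
  prefix made of honest rounds. By Lemma~\ref{lem:round}, these rounds
  encode a history of $\PP_{r^+}$. So $\eps(N_{r^+})$ fixes $h_0$, and its
  sections at $h_0$ lie in $\eps(F_{r^+})$. By
  Corollary~\ref{cor:dressed}, the group $\eps(N_{r^+}^{[2]})$ also fixes
  the next fragment of $h$, if there is one. If $h$ continues further,
  then that fragment is a round which is not honest, and the sections
  after it lie in some $F(Y_j)$. Those of $\eps(N_{r^+}^{[3]})$ then lie in
  $F(Y_j)^{[1]}$, which fixes the remainder of $h$.
\end{proof}

\begin{corollary}\label{cor:orbits}
  The group $F_{r_0}$ has arbitrarily large orbits on the histories of
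  $\PP_{r_0}$.
\end{corollary}
\begin{proof}
  Let $h'$ be a history of $\PP_{r^+}$, and choose a tape $z$ holding its
  initial vertex. By Lemma~\ref{lem:turing}, there is a sequence $h$ of
  honest rounds of $\PP_r$ that encodes $h'$. By Lemma~\ref{lem:round}, the
  orbit of $h$ under $\lambda_z\eps(F_{r^+})$ has the same size as the
  orbit of $h'$. So every orbit size at level $r^+$ is reached or exceeded
  at level $r$.

  At any level $r$, consider phase (3) with $\sigma=0$ throughout. The
  agent $(i,0)$ adds $1$ to the $x$-digit of the $i$th test and changes
  nothing else. This gives an orbit of size at least $p^{n(r)}$. Apply
  this at the levels $r_0^+,r_0^{++},\dots$
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Proof of Theorem~\ref{thm:frattini}}
So far we have followed only well-formed words. We now show that every
word which is deep enough in the Frattini series becomes well-formed
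within four fragments. Put $D=4\kappa$. By Lemma~\ref{lem:cost}
and~\eqref{eq:add}, the group $F_r^{[D]}$ fixes every history made of at
most four fragments.

\begin{lemma}\label{lem:normal}
  Let $h$ be a history of $\PP_r$ made of a fragment followed by three
  rounds. There are a tape $z$, an element $g\in F_r$, an admissible set
  $\Sigma$ and a homomorphism $\pi\colon F_r^{[D]}\to F(\Sigma)$ such that,
  for all $w\in F_r^{[D]}$,
  \[|\pi(w)|\le|w|,\qquad
    w@h\equiv g^{-1}\,\lambda_z(\pi(w))\,g\pmod{R_r}.\]
  Moreover, if $w$ contains no agent whose address is the cell $i$, then
  $u_i=0$ for every letter $(u,b,\omega)$ of $\pi(w)$.
\end{lemma}
\begin{proof}
  Write $h=h_1h_2h_3$, where $h_1$ consists of the initial fragment and
  the next round, and $h_2$ consists of the two sorting instructions that
  follow.

  The map $w\mapsto w_1=w@h_1$ is a homomorphism on $F_r^{[2\kappa]}$. In
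  the last round of $h_1$, the sweep overwrites the memory of every agent
  whose address is a cell, and the last instruction cleans every
  buffer. Hence $w_1$ is a word in $b_1,b_2$, the leaves, and the agents
  $a_1,\dots,a_m$ associated with the tape $z_0$ written by that sweep.

  Let $t_1,t_2$ be the $t$-digits of $h_2$. Give each occurrence of an
  agent in $w_1$ the \emph{position} $(t_1+s_1,t_2+s_2)\in K^2$, where
  $s_j$ is the exponent sum of $b_j$ in the prefix that precedes it. The
  section $w_1@h_2$ is obtained from $w_1$ by deleting all agents except
  the $a_i$ at position $(0,0)$, the $1$-leaves at position $(1,0)$ and the
  $2$-leaves at position $(0,1)$. Let $w_2$ be the word formed by these
  surviving agents. On the words $w_1$ in which $b_1,b_2$ have exponent
  sums divisible by $p$, the map $w_1\mapsto w_2$ is a homomorphism, and
  \[w_1@h_2\equiv g_0^{-1}\,\widehat{w_2}\,g_0\pmod{R_r},
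    \qquad g_0=b_1^{t_1}b_2^{t_2}.\]
  Here $\widehat{w_2}$ is obtained from $w_2$ by replacing each
  $(\ell_j,\omega)$ by $b_j(\ell_j,\omega)b_j^{-1}$. The congruence holds
  because $b_1,b_2$ commute and have order dividing $p$ modulo $R_r$.

  Next replace each occurrence of $(\ell_j,\omega)^{\pm1}$ in $w_2$ by
  $(u,b_j,\omega)^{\pm1}$, where $u\in K^m$ lists the exponent sums of
  $a_1,\dots,a_m$ in the prefix that precedes it. Delete the $a_i$, and call
  the result $w_3\in F(Y)$. On the words $w_2$ in which the $a_i$ have
  exponent sums divisible by $p$, the map $w_2\mapsto w_3$ is a
  homomorphism, and $\widehat{w_2}\equiv\lambda_{z_0}(w_3)$ modulo $R_r$.

  Altogether $w\mapsto w_3$ is a homomorphism $F_r^{[2\kappa+2]}\to F(Y)$
  that does not increase length. Let $h_3'$ be the image of $h_3$ under
  $g_0^{-1}$. It consists of a fragment and a round, so it is fixed by
  $F(Y)^{[4]}$. Since $D\ge2\kappa+6$, the formula $\pi(w)=w_3@h_3'$ defines
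  a homomorphism on $F_r^{[D]}$. By Lemma~\ref{lem:round}, its values lie in
  $F(\Sigma)$ for some admissible $\Sigma$. By Lemma~\ref{lem:relations},
  the required congruence holds with $g=g_0@h_3'$ and with $z$ the final
  tape.

  For the last claim, note that sections never change the address of an
  agent, nor the first coordinate of a dressed leaf. If the address $i$ is
  absent from $w$, then $a_i$ is absent from $w_2$.
\end{proof}

Let $W_r(d,L)$ be the subgroup of $F_r$ generated by the words of length
less than $L$ in $F_r^{[d]}$.

\begin{proposition}\label{prop:induction}
  Let $r\ge r_0$.
  \begin{enumerate}
  \item We have $W_r(D+1,n(r))\le N_r$.
  \item If $W_{r^+}(d,L)^{[e]}\le N_{r^+}$, then
    $W_r(d+D,L)^{[e+3]}\le N_r$.
  \end{enumerate}
\end{proposition}
\begin{proof}
  All the words concerned lie in $F_r^{[D]}$, so they fix the histories
  made of at most four fragments. Every other history begins with some $h$
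  as in Lemma~\ref{lem:normal}. Since $N(o)$ is normal and contains $R_r$,
  it suffices to show that $\lambda_z(\pi(w))\in N(o)$ for each such $h$.

  For the first claim, let $w\in F_r^{[D+1]}$ have length less than
  $n(r)$. Then some tape cell $i$ is the address of no agent in $w$, and
  all letters of $\pi(w)$ have $u_i=0$. In an admissible set that meets
  both sides, the coordinate $u_i$ is constant on each side, and its two
  values differ by $1$. So all letters of $\pi(w)$ have the same side
  $j$. The exponent sums of $\pi(w)$ are divisible by $p$, hence
  $\pi(w)\in F(Y_j)^{[1]}$, and Corollary~\ref{cor:dressed} applies.

  For the second claim, let $w\in W_r(d+D,L)^{[e+3]}$. If $\Sigma=Y_j$, then
  $\pi(w)\in F(Y_j)^{[1]}$ and we conclude in the same way. Otherwise
  $\Sigma=u+\eps(Q_{r^+})$. Identifying $\Sigma$ with $Q_{r^+}$, we may view
  $\pi$ as a homomorphism $\pi'\colon F_r^{[D]}\to F_{r^+}$ that does not
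  increase length, and
  \[\lambda_z(\pi(w))\equiv a^u\,\lambda_z\eps(\pi'(w))\,a^{-u}\pmod{R_r}.\]
  Now $\pi'$ maps $W_r(d+D,L)$ into $W_{r^+}(d,L)$. Therefore
  $\pi'(w)\in W_{r^+}(d,L)^{[e+3]}\le N_{r^+}^{[3]}$, and
  Corollary~\ref{cor:lift} applies.
\end{proof}

Put $r_{k+1}=r_k^+$. We have $r_k\ge16\tau_k^2$ for all $k$: this is true
for $k=0$, and it implies $r_{k+1}\ge16^{\tau_k}\ge16\cdot4^{\tau_k}$. In
particular $n(r_k)\ge\tau_k$. Apply the first part of
Proposition~\ref{prop:induction} at level $r_k$, and then its second part
$k$ times. We obtain
\begin{equation}\label{eq:main}
  W_{r_0}\big((k+1)D+1,\;\tau_k\big)^{[3k]}\le N_{r_0}\qquad\text{for all }k\ge0.
\end{equation}

It remains to turn $\PP_{r_0}$ into a Mealy automaton. Number its edges
$e_1,\dots,e_M$. The alphabet is $X=K\sqcup\{\#\}$, and a history is
encoded by writing $\#^jtx$ for each $(e_j;t,x)$. The stateset $Q$ consists
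of the identity, the triples $(q,c,j)$ and the triples
$\langle q,j,t\rangle$. Here $q\in Q_{r_0}$, $c$ is a vertex, $t\in K$, and
$0\le j\le M$, with $j\ge1$ in triples of the second kind. The transitions
are as follows, the action of $q$ being that given by the instruction on
$e_j$.
\begin{itemize}
\item If $j<M$, the state $(q,c,j)$ copies $\#$ and moves to $(q,c,j+1)$.
\item If $j\ge1$ and $e_j$ starts at $c$, the state $(q,c,j)$ reads a digit
  $t$, outputs the first coordinate of $(t,0)^q$, and moves to
  $\langle q,j,t\rangle$.
\item The state $\langle q,j,t\rangle$ reads a digit $x$ and outputs the
  second coordinate of $(t,x)^q$. It moves to $(q@(t,x),c',0)$, where $c'$
  is the endpoint of $e_j$, or to the identity if $q$ dies.
\item In all other cases the state copies the letter and moves to the
  identity.
\end{itemize}
Every state fixes $\#$ and translates $K$, so this is an invertible Mealy
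automaton $\Phi$.

For $w\in F_{r_0}$ and a vertex $c$, let $w_c\in F(Q)$ be obtained by
replacing each $q$ by $(q,c,0)$. Then $w_c$ acts on the encodings of
histories starting at $c$ as $w$ acts on these histories. By
Corollary~\ref{cor:orbits}, the group $G(\Phi)$ is infinite.

If $w\in N_{r_0}$, then $w_c$ is trivial in $G(\Phi)$. Indeed, take the
longest prefix of a string that encodes a history starting at $c$; it is
fixed. The only later letter that could be changed is the digit $t$ of an
incomplete block $\#^jt$, where $e_j$ continues the path. That digit is
fixed too, since $w$ fixes the history extended by $(e_j;t,0)$.

Consider finally arbitrary words in $F(Q)$, acting on a string $\xi$ that
contains a digit. Write $\xi=\#^a\xi_0\xi_1$, where $\xi_0$ is the first
maximal block of digits. No state changes a digit of $\xi_0$ beyond the
second, so $F(Q)^{[2]}$ fixes $\#^a\xi_0$. Sections at $\#^a\xi_0$ involve
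only the identity and states of the forms $(q,c,0)$ and
$\langle q,j,t\rangle$. They all fix $\xi_1$, unless $\xi_1$ begins with
$\#^j$ followed by a digit, for some $1\le j\le M$. In that case let $c$ be
the origin of $e_j$. All these states other than the $(q,c,0)$ act
trivially on the strings that begin in this way, and may be deleted. We
thus obtain a homomorphism $\phi\colon F(Q)^{[2]}\to F_{r_0}$, depending on
$\xi$ and not increasing length, such that $w$ fixes $\xi$ whenever
$\phi(w)\in N_{r_0}$.

Take $C=2D+3$. For $k\ge1$ we have $Ck-2\ge(k+1)D+1$ and $Ck\ge3k$. So
$\phi$ maps the words of length less than $\tau_k$ in $F(Q)^{[Ck]}$ into
$W_{r_0}((k+1)D+1,\tau_k)$. By~\eqref{eq:main}, the group $H_k^{[Ck]}$ fixes
$\xi$. As $\xi$ is arbitrary, Theorem~\ref{thm:frattini} is proved.\qed

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Proof of Theorem~\ref{thm:engel}}
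Let $G=G(\Phi)$ be as in Theorem~\ref{thm:frattini}. Let $g,h\in G$ be
represented by words of length at most $L$, and put $l=\log^*L$. We use the
following consequence of the growth of $\tau_k$. For every constant $A_0$
there is $k_0\ge1$ such that
\begin{equation}\label{eq:tower}
  A_0^{A_0^k}\,L\le A_0^{A_0^k}\,\tau_{k-1}<\tau_k\qquad\text{whenever }k\ge l+k_0.
\end{equation}

The word $g^{p^{Ck}}$ lies in $F(Q)^{[Ck]}$ and has length at most
$p^{Ck}L$. By~\eqref{eq:tower}, it represents an element of $H_k$ for
$k=l+k_0$, with $k_0$ a constant. Hence the order of $g$ divides
$p^{2C(l+k_0)}$. So $G$ is a $p$-group, with the stated bound on orders. It
is not nilpotent, because finitely generated nilpotent torsion groups are
finite.

The remaining assertion is the case $w=[x,y]$ of the next proposition. For
a word $w(x,y)$, define its iterates by $w_0=x$ and $w_{c+1}=w(w_c,y)$.

\begin{proposition}\label{prop:iterate}
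  Suppose that in $w(x,y)$ the exponent sum of $y$ is $0$ and that of $x$ is
  divisible by $p$. There is a constant $A$ such that $w_c(g,h)=\one$
  whenever $g,h\in G$ have length at most $L$ and $c\ge A^{1+\log^*L}$.
\end{proposition}
\begin{proof}
  Write $w=\prod_\nu(x^{y^{s_\nu}})^{\epsilon_\nu}$, with at most $|w|$
  factors and $\epsilon_\nu=\pm1$. Let $m$ be the order of $h$; it is a power
  of $p$, and $m\le p^{2C(l+k_0)}$. Let $\Gamma$ be the free group on letters
  $x_i$ with $i\in\Z/m\Z$, and define an endomorphism of $\Gamma$ by
  \[\theta(x_i)=\prod_\nu x_{i+s_\nu}^{\epsilon_\nu}.\]
  Let $f\colon\Gamma\to F(Q)$ send $x_i$ to the word $g^{h^i}$, for
  $0\le i<m$. By induction on $c$, the word $f\theta^c(x_i)$ represents
  $w_c(g,h)^{h^i}$ in $G$. Its length is at most $|w|^c(2m+1)L$.

  On $\Gamma/\Gamma^{[1]}\cong K[T]/(T^m-1)$, the map $\theta$ is
  multiplication by $\sum_\nu\epsilon_\nu T^{s_\nu}$. This element is a
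  multiple of $T-1$, because $p$ divides $\sum_\nu\epsilon_\nu$. Since
  $(T-1)^m=T^m-1$, we get $\theta^m(\Gamma)\le\Gamma^{[1]}$, and then
  $\theta^{md}(\Gamma)\le\Gamma^{[d]}$ for all $d$.

  By~\eqref{eq:tower} and the bound on $m$, there is a constant $k_1$,
  independent of $g$ and $h$, such that $k=l+k_1$ satisfies
  $|w|^{mCk}(2m+1)L<\tau_k$. The words $f\theta^{mCk}(x_i)$ then lie in
  $F(Q)^{[Ck]}$ and have length less than $\tau_k$. So the image of
  $f\theta^{mCk}(\Gamma)$ in $G$ lies in $H_k$. For $c\ge2mCk$ we have
  \[f\theta^c(\Gamma)\le f\theta^{mCk}\big(\Gamma^{[Ck]}\big),\]
  whose image in $G$ lies in $H_k^{[Ck]}=\{\one\}$. Finally $2mCk$ is at most
  exponential in $l+1$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Other identities}\label{ss:other}
The torsion and Engel properties are the best-known \emph{iterated
  identities}; see Erschler~\cite{erschler} for the general theory. Let us
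say that a group \emph{eventually satisfies} $w(x,y)$ if, for all its
elements $g,h$, we have $w_c(g,h)=\one$ for all large $c$.

\begin{theorem}
  The infinite automaton group $G$ of Theorem~\ref{thm:engel} eventually
  satisfies every word $w(x,y)$ that is eventually satisfied by all finite
  $p$-groups.
\end{theorem}
\begin{proof}
  Let $\alpha,\beta$ be the exponent sums of $x,y$ in $w$. In $\Z/p^k\Z$ the
  iteration reads $w_{c+1}=\alpha w_c+\beta y$. If it is eventually zero for
  all $k$ and all initial values, then $\beta=0$, and then $p$ divides
  $\alpha$. So Proposition~\ref{prop:iterate} applies.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Closing remarks}
The automaton $\Phi$ can be computed from $p$, but it is far too large to be
drawn, and we have made no attempt to reduce its size. The proof uses no
computer calculation.

The letter $\#$ is fixed by all states. It lets the input choose a path in
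the program, and it synchronizes states that start in different phases. As
a consequence, $G$ is not transitive on the levels of the tree, and $\Phi$
has one letter more than the automata considered
in~\cite{bartholdi}, which act on $p$ letters by powers of a $p$-cycle. The
algorithm of~\cite{bartholdi} is also designed for contracting groups, and
our argument does not go through contraction. The following questions are
therefore left open.

\begin{question}
  Is there a non-nilpotent Engel automaton group that is transitive on all
  levels of its tree? Is there one over a two-letter alphabet?
\end{question}

\begin{question}
  Is every contracting automaton group that is Engel nilpotent?
\end{question}

Golod's groups are Engel for a stronger reason than ours: all their
two-generated subgroups are finite.

\begin{question}
  Is there an infinite automaton group all of whose two-generated subgroups
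  are finite?
\end{question}

\begin{thebibliography}{99}
\bibitem{aleshin} S.~V. Aleshin, Finite automata and the Burnside problem for
  periodic groups, \emph{Mat. Zametki} \textbf{11} (1972), 319--328.

\bibitem{bartholdi} L.~Bartholdi, Decidability problems in automaton
  semigroups, arXiv:1705.04598 (2017).

\bibitem{bm} L.~Bartholdi and I.~Mitrofanov, The word and order problems for
  self-similar and automata groups, \emph{Groups Geom. Dyn.} \textbf{14}
  (2020); arXiv:1710.10109.

\bibitem{drs} B.~Durand, A.~Romashchenko and A.~Shen, Fixed-point tile sets
  and their applications, \emph{J. Comput. System Sci.} \textbf{78} (2012),
  731--764.

\bibitem{erschler} A.~Erschler, Iterated identities and iterational depth of
  groups, \emph{J. Mod. Dyn.} \textbf{9} (2015), 257--284.

\bibitem{fgn} G.~A. Fern\'andez-Alcober, A.~Garreta and M.~Noce, Engel
  elements in some fractal groups, arXiv:1801.04595 (2018).

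\bibitem{fnt} G.~A. Fern\'andez-Alcober, M.~Noce and G.~M. Tracey, Engel
  elements in weakly branch groups, arXiv:1910.07296 (2019).

\bibitem{gacs} P.~G\'acs, Reliable cellular automata with self-organization,
  \emph{J. Stat. Phys.} \textbf{103} (2001), 45--267.

\bibitem{gillibert} P.~Gillibert, An automaton group with undecidable order
  and Engel problems, \emph{J. Algebra} \textbf{497} (2018), 363--392.

\bibitem{golod} E.~S. Golod, Some problems of Burnside type,
  \emph{Proc. Internat. Congr. Math. (Moscow, 1966)}, Mir, Moscow, 1968,
  284--289.

\bibitem{grigorchuk} R.~I. Grigorchuk, On Burnside's problem on periodic
  groups, \emph{Funktsional. Anal. i Prilozhen.} \textbf{14} (1980), 53--54.

\bibitem{gupta-sidki} N.~Gupta and S.~Sidki, On the Burnside problem for
  periodic groups, \emph{Math. Z.} \textbf{182} (1983), 385--388.

\bibitem{petschick:period} J.~M. Petschick, Groups of small period growth,
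  arXiv:2201.04525 (2022).

\bibitem{petschick:engel} J.~M. Petschick, On finitely generated Engel branch
  groups, \emph{J. London Math. Soc.} (2) \textbf{110} (2024).

\bibitem{wilson} J.~S. Wilson, Two-generator conditions for residually finite
  groups, \emph{Bull. London Math. Soc.} \textbf{23} (1991), 239--248.
\end{thebibliography}
\end{document}
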